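# Sorting X + Y in Optimal Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given two lists $X$ and $Y$ of $n$ real numbers, how fast can their $n^2$ pairwise sums be sorted? We give a Las Vegas algorithm that takes $O(n^2)$ expected time. Its only operations on real numbers are additions, subtractions, and comparisons.

The bound matches the size of the output. For randomized algorithms, it settles a question of Berlekamp that appears in Fredman's 1976 paper on sorting with partial information. Fredman proved that $O(n^2)$ comparisons suffice, but the running time for real inputs has remained $O(n^2\log n)$.

The algorithm hashes the sums into a tree of clusters and then orders the children of each cluster. Two counting arguments show that the information needed for these steps is shared by many sums, so it can be learned from small samples.

## 1 Introduction

In the problem of *sorting $X+Y$*, the input is two lists $X$ and $Y$ of $n$ real numbers, and the output is the list of all $n^2$ pairs $(x,y)$ in order of $x+y$. Fredman [Fre76], who credits the problem to Berlekamp, proved that $N$ items whose order is one of $T$ known possibilities can be sorted with $\log T+2N$ comparisons. He deduced that $X+Y$ can be sorted with $O(n^2)$ comparisons. His method gives no fast way to choose them. Whether any algorithm beats the $O(n^2\log n)$ time of ordinary sorting is Problem 41 of The Open Problems Project [TOPP].

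When the partial information is a set of comparison outcomes, Haeupler, Hladík, Iacono, Rozhoň, Tarjan, and Tětek [HHI+25] achieve optimal time as well as an optimal number of comparisons. Their theorem does not help with $X+Y$, because knowing that the rows and columns of the table of sums are sorted leaves $2^{\Theta(n^2\log n)}$ possible orders [HPSS75]. A faster algorithm must use the additive relations among the sums.

We obtain optimal time for both real and integer inputs.

**Theorem 1.1.** *There is a Las Vegas algorithm that, given lists $X$ and $Y$ of $n$ real numbers, sorts $X+Y$ in $O(n^2)$ expected time. It uses words of $O(\log n)$ bits, and it only adds, subtracts, and compares real numbers.*

**Theorem 1.2.** *For every word length $w\ge\log n$, if $X$ and $Y$ are lists of $n$ integers of $w$ bits, then a word RAM can sort $X+Y$ in $O(n^2)$ expected time.*

In particular, $O(n^2)$ expected time suffices to sort the distances among $n$ points on a line, and to multiply two $n$-term sparse polynomials with the output in order of degree. The hidden constants are large. We leave open whether randomization is necessary.

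The algorithm has three ingredients.

1. We choose polylogarithmically many scales and simulate rounding at each of them by solving a small linear system. This defines a tree of clusters of sums.
2. We build the tree in constant time per sum. One word can describe the path of a sum through the tree, provided that its bits are spent on the levels where the path branches. We partition the table of sums into tiles so that one allocation of bits serves almost all of a tile.
3. We sort the children of each cluster. Between nearby scales, radix sort suffices. Between distant scales, the order is almost always determined by just one of the two summands, through a ranking that can be learned by sampling.

**Roadmap.** Section 2 describes the model and two repair procedures, and Section 3 reviews related work. Section 4 defines the cluster tree and presents the algorithm. Section 5 builds the tree, and Section 6 orders it. Appendix A constructs the rounding maps.

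## 2 Preliminaries

### 2.1 Model and Notation

We use a word RAM with $\Theta(\log n)$-bit words, the usual arithmetic and Boolean instructions, and random words. It also has real registers, which can be added, subtracted, and compared. There is no real multiplication or floor function. Logarithms have base two unless indicated, $n$ is sufficiently large, and $N=n^2$.

Let $A$ be the disjoint union of $X$ and $Y$. We call its $2n$ members *items* and regard them as the basis vectors of $\mathbb Q^A$. Each vector $v$ has a real *value* $\operatorname{val}(v)$, defined by linearity, and we compare vectors by value. A *sum* is a vector $x+y$ with $x\in X$ and $y\in Y$. The set of all $N$ sums is $Z$.

We assume that sums have distinct values. To ensure this, replace $x_i$ by $x_i+\epsilon ni$ and $y_j$ by $y_j+\epsilon j$, and treat $\epsilon$ symbolically. The algorithm can make only finitely many different tests, so a sufficiently small real $\epsilon>0$ gives the same outcomes.

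A *gap* is a pair $s<s'$ of sums adjacent in sorted order. Its vector is $s'-s$, and its *length* is the value of this vector. After sorting $X$ and $Y$, we can find the successor of a sum in $O(n)$ time by a two-pointer scan. Hence we can sample a uniformly random gap in $O(n)$ time. We can select the sum of a given rank in $O(n\log n)$ time [FJ82].

An event is *likely* if it has probability $1-O(1/\log n)$. We shall assume a constant number of likely events. To justify this, stop the algorithm after $N\log n$ steps, check its output in $O(N)$ time, and run mergesort if it has not succeeded. The result is always correct, and failures of likely events add only $O(N)$ to the expected time.

### 2.2 Repairing an Almost Sorted List

**Lemma 2.1.** *Consider a list of $m$ distinct numbers.*

*(a) If deleting $r$ entries leaves it sorted, it can be sorted in $O(m+r\log m)$ time.*

*(b) If all but $r$ entries are immediately followed by their successors in sorted order, it can be sorted in $O(m+r\log^2m)$ time.*

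*Proof.* Part (a) is standard [CK80]. Push the entries onto a stack, except that an entry smaller than the top is discarded together with the top. Each discarded pair contains one of the $r$ entries. Sort the discarded entries and merge them with the stack.

For (b), cut the list into blocks of $\lceil\log m\rceil$ entries, and sort the blocks by their first entries in $O(m)$ time. All but $r$ blocks are intervals of the sorted order. Deleting the other blocks leaves a sorted list, so (a) applies. ∎

## 3 Related Work

**Sorting $X+Y$.** Lambert [Lam92] and Steiger and Streinu [SS95] gave explicit algorithms that make $O(n^2)$ comparisons but do not improve the $O(n^2\log n)$ time bound. Kane, Lovett, and Moran [KLM19] constructed linear decision trees of depth $O(n\log^2n)$, again without a fast implementation. For integers, general-purpose sorting takes $O(n^2\sqrt{\log\log n})$ expected time [HT02].

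A preprint of Mundhra [Mun25] claims $O(n^2)$ time for inserting the rows of the table into a list by forward scans. That bound does not hold. If $x_i=i$ and $y_j=nj$, the scan for row $i$ passes $\Theta(in)$ entries, so the total time is $\Theta(n^3)$.

**From reals to integers.** Frank and Tardos [FT87] replace reals by integers while preserving the signs of small linear combinations, in polynomial time. Fischer, Polak, and Schmidt [FPS26] reduce real 3SUM to integer 3SUM by applying this theorem to a small generating set, obtained from a graph of popular differences; see also [FS26]. Appendix A likewise passes to few generators before doing linear algebra. Its analysis uses a sampling argument in the style of [KKT95].

**Other techniques.** Section 5.4 is an application of signature sort [AHNR98]. Packing almost additive hash values into words is familiar from 3SUM [BDP08]. Limiting the number of scales by counting longer sums, as in Section 6.2, is inspired by [KLM19].

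Section 6.3 combines an argument from monotonicity testing [EKK+00], entropy increments of random walks [KV83], correlated sampling [KT02], and self-correction in the spirit of [BLR93]. Lemma 6.7 uses standard region growing for feedback arc sets [LR99, Sey95], after deleting short cycles much as in [Tre08].

## 4 Sorting with a Cluster Tree

### 4.1 Scales and Rounding

We use thresholds $\delta_1>\dots>\delta_D>0$, and set $\delta_0=\infty$ and $\delta_{D+1}=0$. A level $l\in\{0,\dots,D\}$ is *short* if $1\le l<D$ and $\delta_l\le n^7\delta_{l+1}$. Otherwise it is *long*. Let $\nu=\log^{-50}n$.

**Lemma 4.1.** *In $n\log^{O(1)}n$ time we can choose $D=O(\log^{52}n)$ thresholds with $\delta_l\ge n\delta_{l+1}$ so that the following is likely. For every long level $l$, at most $\nu N$ gaps have length in $[\delta_{l+1}/n^3,\delta_l]$.*

*Proof.* Sample $\lceil\log^{52}n\rceil$ gaps. For each sampled length $\gamma$, form the candidates $n^4\gamma$ and $\gamma/n^2$. Scan the candidates in decreasing order. Keep the first, and then each one that is at most $1/n$ times the last one kept. (We store the thresholds multiplied by $n^2$, so no division is needed.)

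For each sampled $\gamma$ there are thresholds in $[n^4\gamma,n^5\gamma)$ and in $[\gamma/n^2,\gamma/n)$. Thus $\gamma\in[\delta_{l+1}/n^3,\delta_l]$ implies $\delta_l<n^5\gamma$ and $\delta_{l+1}\ge\gamma/n^2$, so $l$ is short. Finally, it is likely that every $\lceil\nu N\rceil$ gaps consecutive in order of length include a sampled gap. ∎

We cannot compute $\lfloor\operatorname{val}(s)/\delta_l\rfloor$, since the quotient may be arbitrarily large. The next lemma, proved in Appendix A, supplies a substitute. Let $u=n^{1.995}$.

**Lemma 4.2.** *In $O(n^{1.98})$ expected time we can compute linear maps $\varphi_1,\dots,\varphi_D:\mathbb Q^A\to\mathbb Q$, whose values on items are binary fractions of $O(n^{0.71})$ bits, so that the following is likely. There are subspaces $\Lambda_1\supseteq\dots\supseteq\Lambda_D$ such that:*

*(a) All but $u$ gaps are* faithful, *meaning that the gap's vector lies in $\Lambda_l$ whenever its length is at most $\delta_l$.*

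*(b) Let $v$ be a difference of two sums. If $v\in\Lambda_l$, then $|\varphi_l(v)-\operatorname{val}(v)/\delta_l|\le n^{-20}$. Otherwise $|\varphi_l(v)|\ge2$.*

Choose a random prime $p\in[n^8,2n^8]$. For each $l$, choose a uniform offset in $[0,p)$ with $\lceil20\log n\rceil$ fractional bits, and add it to $\varphi_l(x)$ for all $x\in X$. This does not affect differences of sums. The *level-$l$ name* of a sum $s$ is $\lfloor\varphi_l(s)\rfloor\bmod p$. A nonzero difference of two such floors has $O(n^{0.71})$ prime factors. Hence it is likely that, at every level, different floors give different names.

Next we remove the sums that are close to a rounding boundary. Let $k=\lceil\log^{1/4}n\rceil$. At level $l$, give each item $a$ two $k$-bit *tags*: the leading bits of the fractional parts of $\varphi_l(a)$ and of $\varphi_l(a)/p$. A sum $x+y$ is *irregular* if, at some level, two corresponding tags of $x$ and $y$ add up to $-2$, $-1$, or $0$ modulo $2^k$. Otherwise it is *regular*.

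By the choice of offsets, a sum is irregular at a given level with probability $O(2^{-k})$. It is therefore likely that at most $N/\log n$ sums are irregular. Grouping the items by tag lists these sums in $o(N)$ expected time.

If $s=x+y$ is regular, then $\varphi_l(s)$ is at least $2^{-k}$ away from every integer, and its level-$l$ name is

$$I_l(x)+I_l(y)+c_1-pc_2,\qquad\text{where } I_l(a)=\lfloor\varphi_l(a)\rfloor\bmod p. \tag{1}$$

Here $c_1,c_2\in\{0,1\}$ are the carries produced by adding the two pairs of tags.

### 4.2 The Cluster Tree

For $1\le l\le D$, a *level-$l$ cluster* is a maximal set of regular sums with the same level-$l$ name. At level $0$ there is one cluster, containing all regular sums. At level $D+1$ the clusters are singletons. We write $C_l(s)$ for the level-$l$ cluster containing $s$.

Set $\|v\|_l=|\operatorname{val}(v)|/\delta_l$ if $v\in\Lambda_l$, and $\|v\|_l=\infty$ otherwise. Set $\|v\|_0=0$. These functions satisfy the triangle inequality, and $\|v\|_i\le\|v\|_j/n$ for $i<j\le D$.

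**Lemma 4.3.** *Let $1\le l\le D$, and let $s,s',s''$ be regular.*

*(a) If $s'\in C_l(s)$, then $\|s-s'\|_l\le1$. If $\|s-s'\|_l\le1/n$, then $s'\in C_l(s)$.*

*(b) A set of regular sums of diameter $O(1)$ under $\|\cdot\|_l$ meets $O(1)$ level-$l$ clusters.*

*(c) If $s<s''<s'$, $s'\in C_l(s)$, and $s''-s\in\Lambda_l$, then $s''\in C_l(s)$.*

*Proof.* Within a cluster, the values of $\varphi_l$ differ by at most $1-2^{1-k}$. Conversely, regular sums whose values under $\varphi_l$ differ by less than $2^{-k}$ have the same floor. Since $2^{-k}>2/n$, parts (a) and (b) follow from Lemma 4.2(b). In (c), both $s''-s$ and $s'-s''$ lie in $\Lambda_l$, so $\varphi_l(s)-n^{-20}\le\varphi_l(s'')\le\varphi_l(s')+n^{-20}$. ∎

By (a), the clusters are nested. They form the *cluster tree*, which we store with its unary nodes suppressed. For each level-$l$ cluster with at least two children, choose one sum from each child. These sums form a *level-$l$ family*. The families have total size at most $2N$.

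> **Algorithm 1: Cluster Sort**
>
> 1. Compute the thresholds, the maps $\varphi_l$, and the irregular sums.
> 2. Build the cluster tree (Section 5).
> 3. Sort every family (Section 6), and order the children of each cluster accordingly.
> 4. List the leaves from left to right, and sort this list by Lemma 2.1(b).
> 5. Sort the irregular sums by mergesort, and merge the two lists.

### 4.3 Efficiency of Cluster Sort

Step 4 is needed because a cluster may fail to be an interval of the sorted order. Such failures are rare.

**Lemma 4.4.** *In the list of leaves, all but $O(Du)$ sums are immediately followed by their successors among the regular sums.*

*Proof.* Split each cluster into *pieces*, its maximal runs in the sorted order of the regular sums. Suppose $s$ ends a piece that is not the last piece of its cluster. By Lemma 4.3(a) and (c), an unfaithful gap lies between $s$ and the next regular sum. Thus each level has at most $u$ such pieces, and the clusters with more than one piece have at most $2Du$ pieces in total.

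Let $s<s'$ be adjacent regular sums that are not separated by an end of one of these pieces. Then every cluster containing exactly one of $s$ and $s'$ is an interval. In particular, the children $C\ni s$ and $C'\ni s'$ of their lowest common cluster are adjacent intervals, so Step 3 makes them consecutive. Each cluster below $C$ that contains $s$ is an interval ending at $\max C$, and is therefore a last child. Hence $s$ is the last leaf of $C$. Symmetrically, $s'$ is the first leaf of $C'$. ∎

Steps 1, 4, and 5 thus take $O(N)$ expected time. Theorems 5.1 and 6.1 below give the same bound for Steps 2 and 3. This proves Theorem 1.1.

For Theorem 1.2, break ties by using the integers $n^2x_i+ni$ and $n^2y_j+j$. Every number placed in a real register is then an integer of $O(w+\log n)$ bits, so each real operation takes constant time.

## 5 Building the Cluster Tree

**Theorem 5.1.** *The cluster tree can be built in $O(N)$ expected time.*

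### 5.1 Signatures and Exit Levels

Let $g=2^{\lceil\log^{2/3}n\rceil}$ and $M=\lceil60\log_gn\rceil$. Choose independent random primes $q_1,\dots,q_M\in[g^2,2g^2]$.

A *format* is a nondecreasing sequence $l_1,l_2,\dots$ of at most $M$ levels from $\{1,\dots,D\}$. There are at most $(D+1)^M=g^{o(1)}$ formats. The *signature* of a regular sum in this format is the string whose $j$-th *field* is its level-$l_j$ name modulo $q_j$. A signature has $O(\log n)$ bits. Two sums in different level-$l_j$ clusters agree in field $j$ with probability at most $1/g$, independently for different $j$.

**Lemma 5.2.** *After $n^{1+o(1)}$ preprocessing time, the signature of any regular sum in any format can be computed in constant time.*

*Proof.* For each item $a$ and each format, pack the residues $I_{l_j}(a)\bmod q_j$ into one word and the corresponding tags into another. The tags of two items occupy $4kM=o(\log n)$ bits. One table lookup therefore gives all the corrections $(c_1-pc_2)\bmod q_j$ required by (1). Add these to the two words of residues. Each field is now less than $3q_j$, so two packed conditional subtractions complete the reduction. ∎

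Let $S$ contain each regular sum independently with probability $1/g$. A cluster is *big* if it contains at least $g^4$ members of $S$. By Chernoff bounds, the following are likely:

- The root is big, and $|S|\le2N/g$.
- Big clusters have size at least $g^5/2$, and all other clusters have size at most $2g^5$.
- Every cluster of size at least $g^2$ meets $S$.

Let $\operatorname{exit}(s)$ be the first level $l$ at which $C_l(s)$ is not big. In $O(D|S|)$ expected time we build the tree of big clusters, a dictionary of their names, and the exit levels of the members of $S$. We can then test a guess for any exit level in constant time, or find it by binary search in $O(\log\log n)$ time. Our main task is to guess correctly for almost all sums.

### 5.2 Tiles

For a vector $z$, let

$$R_l(z)=\bigl|\{(s',y')\in Z\times Y:\ \|s'+y'-z\|_l\le2\}\bigr|.$$

This count is nonincreasing in $l$, and $R_0(z)=n^3$. We shall show that if $z$ is close to $s+y_0$, then the clusters of $s$ usually shrink no faster than this count, up to a factor of $g$:

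$$\frac{|C_i(s)|}{|C_j(s)|}\le g\,\frac{R_i(z)}{R_j(z)}. \tag{2}$$

Call a pair $(s,y_0)$, with $s$ regular and $y_0\in Y$, *exceptional* if (2) fails for some $0\le i<j\le D$ and some $z$ with $\|s+y_0-z\|_j\le1$.

**Lemma 5.3.** *There are $O(D^2n^3/g)$ exceptional pairs.*

*Proof.* Fix $i<j$, an item $y_0$, and a level-$i$ cluster $C$. Let $C^1,C^2,\dots$ be the level-$j$ clusters in $C$, and choose $s_r\in C^r$. Define

$$U_r=\{(s',y')\in Z\times Y:\|s'+y'-s_r-y_0\|_j\le4\},\qquad U=\bigcup_rU_r.$$

By Lemma 4.3(b), each pair belongs to $O(1)$ of these sets, so $\sum_r|U_r|=O(|U|)$.

Suppose $s\in C^r$ and $\|s+y_0-z\|_j\le1$. The triangle inequality gives $R_j(z)\le|U_r|$. Every $(s',y')\in U$ satisfies $\|s'+y'-z\|_i\le4/n+1+1/n\le2$, so $R_i(z)\ge|U|$. Consequently (2) can fail only if

$$|C^r|<\frac{|C|\,|U_r|}{g\,|U|}.$$

The clusters $C^r$ with this property contain $O(|C|/g)$ sums in total. Now sum over $C$, $y_0$, $i$, and $j$. ∎

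To use the lemma, we need many sums to share the same $z$. Divide the sorted order of $Z$ into *buckets* of $g$ consecutive sums, ignoring fewer than $g$ sums at the end. The *depth* of a bucket is the largest $l$ such that its values span an interval of length at most $\delta_l$.

Select each bucket independently with probability $g^{3/4}/n$. It is likely that $O(n/g^{1/4})$ buckets are selected. Each can be listed in $O(n\log n)$ time by two rank selections and a scan, for a total of $o(N)$.

For $x\in X$, let $B(x)$ be a deepest selected bucket that contains a sum involving $x$, if one exists. For a selected bucket $B$ and an item $y\in Y$, the *tile* $(B,y)$ consists of the regular sums $x+y$ with $B(x)=B$. Its depth $d$ is the depth of $B$. Its *center* is $z=\sigma+y$, where $\sigma$ is the first sum of $B$.

A sum $s$ is *typical* in this tile if $\operatorname{exit}(s)\le d+1$ and (2) holds for all $0\le i<j\le d$.

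Exchanging the roles of $X$ and $Y$ throughout gives a second collection of tiles. There are $O(N/g^{1/4})$ tiles altogether, and each sum is in at most two.

**Lemma 5.4.** *The expected number of regular sums that are typical in no tile is $N/g^{\Omega(1)}$.*

*Proof.* Call $x+y$ *$X$-sparse* if at most $g^{2/3}$ sums in its bucket involve $x$, and define *$Y$-sparse* symmetrically. A bucket has at most $g^{1/3}\cdot g^{1/3}$ sums that are neither. By symmetry, it suffices to show that almost all $X$-sparse regular sums are typical in the first collection.

Fix $x$, and list its $X$-sparse sums by decreasing depth of their buckets. Discard the first $\lceil n/g^{1/24}\rceil$. If any remain, the discarded sums occupy at least $n/g^{17/24}$ buckets. One of these is selected except with probability $\exp(-g^{1/24})$. In that case $B(x)$ is at least as deep as the bucket of every remaining sum.

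Next let $l=\operatorname{exit}(s)-1$. Unless $s$ is among the $g$ smallest or $g$ largest members of the big cluster $C_l(s)$, its bucket lies between the extremes of that cluster and has depth at least $l$. This excludes $O(DN/g^4)$ sums. Thus almost all $X$-sparse regular sums lie in a tile with $\operatorname{exit}(s)\le d+1$.

The expected number of $x$ for which $B(x)$ contains an unfaithful gap is at most $ug^{7/4}/n=n^{0.995+o(1)}$. Discard the sums involving these $x$. For any other $x$, take a sum $x+y_0\in B(x)$. For $s=x+y$ and $j\le d$ we have

$$\|s+y_0-z\|_j=\|(x+y_0)-\sigma\|_j\le1.$$

Hence (2) holds unless $(s,y_0)$ is exceptional. An exceptional pair $(x+y,y_0)$ matters only if the bucket of $x+y_0$ is selected. By Lemma 5.3, the expected number of such pairs is $O(D^2N/g^{1/4})$. ∎

### 5.3 Learning a Format for Each Tile

Given a format and a sum $s$ in a tile of depth $d$, let $s'$ be a member of $S$ whose signature shares the longest prefix of fields with that of $s$. We make three guesses for $\operatorname{exit}(s)$: the level $d+1$, the level $\operatorname{exit}(s')$, and the level of the first field in which the two signatures differ, if any.

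**Lemma 5.5.** *Every tile has a format, not depending on $q_1,\dots,q_M$, such that for each typical sum one of the guesses is correct with probability $1-O(D/g)$.*

*Proof.* Let $z$ and $d$ be the center and depth of the tile. For $0\le l\le d$, put

$$b(l)=\lfloor\log_g(n^3/R_l(z))\rfloor.$$

Since $R_l(z)\ge1$, this nondecreasing function takes values in $[0,3\log_gn]$. Call $l$ a *checkpoint* if it is the first or last level in $[0,d]$ with its value of $b$. For consecutive checkpoints $i<j$, put $9\max\{1,b(j)-b(i)\}$ copies of $j$ in the format. Its length is at most $54\log_gn+9\le M$.

Let $s$ be typical. If $\operatorname{exit}(s)=d+1$, the first guess is correct. Otherwise let $e$ be the first checkpoint with $e\ge\operatorname{exit}(s)$. Then $|C_e(s)|\le2g^5$.

Call a regular sum an *impostor* if it is outside $C_e(s)$ but agrees with $s$ in all fields of level at most $e$. An impostor lies in $C_i(s)\setminus C_j(s)$ for some consecutive checkpoints $i<j\le e$. Put $\Delta=b(e)-b(i)$. By (2), $|C_i(s)|\le2g^{\Delta+7}$. At least $9\max\{1,\Delta\}$ fields have levels in $[j,e]$, and the impostor must agree with $s$ by accident in each of them. The expected number of impostors for this $i$ is therefore at most $2/g$. With probability $1-O(D/g)$ there are none, which we now assume.

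If $C_e(s)$ meets $S$, then $s'\in C_e(s)$. Hence $\operatorname{exit}(s')=\operatorname{exit}(s)$, and the second guess is correct.

Suppose $C_e(s)$ misses $S$. Let $e^-<\operatorname{exit}(s)$ be the preceding checkpoint. The cluster $C_{e^-}(s)$ is big and so meets $S$. Thus the first field in which $s'$ differs from $s$ has level $e$. If $e>\operatorname{exit}(s)$, then $e-e^-\ge2$, which forces $b(e^-)=b(e)$. But then (2) gives $|C_e(s)|\ge|C_{e^-}(s)|/g^2\ge g^2$, so $C_e(s)$ would meet $S$. Hence $e=\operatorname{exit}(s)$, and the third guess is correct. ∎

The algorithm never computes $R_l(z)$. Instead it samples $\lceil\log^3n\rceil$ sums from each nonempty tile, tries every format on them, and keeps a format with the fewest failures. This makes $N/g^{1/4-o(1)}$ trials. By Hoeffding's inequality, it is likely that in every tile the chosen format has a failure rate within $O(1/\log n)$ of the best.

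Apply the chosen format to the whole tile. By Lemmas 5.4 and 5.5, the expected number of sums left without a correct guess is $O(N/\log n)$. We handle these by binary search.

The sums $s'$ are found in two batches, one for the trials and one for the final guesses. Create a record (format, signature) for each query, and for each member of $S$ in each format. There are $O(N)$ records of $O(\log n)$ bits, and we radix sort them. A longest common prefix is attained by the nearest record of $S$ with the same format on one of the two sides. We break ties by a fixed rule, and compute prefix lengths by exclusive-or and table lookup. All exit levels are thus found in $O(N)$ expected time.

### 5.4 Completing the Tree

Group the sums by exit level and by name at that level. This gives the maximal clusters that are not big, and we attach each to its big parent. Each has at most $2g^5$ members, which is small enough for signature sort.

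For each such cluster we maintain a tree with no unary nodes. An internal node labeled $(i,j)$ represents a level-$i$ cluster, and its children represent the level-$j$ clusters inside it. We start with a star labeled by the exit level and $D+1$.

In one round, process each node with $j>i+1$ as follows. Choose fewer than $k$ intermediate levels that divide $[i,j]$ into parts of length at most $\lceil(j-i)/k\rceil$. Use the format containing twelve copies of each chosen level; this is allowed because $12k\le M$. Compute the signature of one sum from each child. Replace the node by the compressed trie of these signatures, treating twelve fields as one character.

The trees always have $O(N)$ nodes in total, so one radix sort and a scan carry out a round in $O(N)$ time. Since $D=k^{O(1)}$, a constant number of rounds suffices.

To detect accidental collisions, take each two consecutive signatures of a node and compare the true names at the last level of their common prefix. If all these checks succeed, the trie is correct. Otherwise rebuild that small cluster level by level, in $O(D)$ expected time per sum. A given small cluster has a collision with probability at most $4g^{10}\cdot DM\cdot g^{-12}$, so rebuilding takes $o(N)$ expected time. This proves Theorem 5.1.

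## 6 Sorting the Families

**Theorem 6.1.** *All families can be sorted in $O(N)$ expected time.*

### 6.1 Short Levels

Let $E_l$ be the union of the level-$l$ families. Its members lie in different level-$(l+1)$ clusters, and $\sum_l|E_l|\le2N$. Put $\alpha_l=\delta_{l+1}/n$. A member of $E_l$ is *crowded* if the next larger member is less than $\alpha_l$ away. The distance between two uncrowded members of one family lies in $[\alpha_l,\delta_l]$.

**Lemma 6.2.** *At most $u$ members of $E_l$ are crowded. If $l$ is long, then $|E_l|=O(\nu N)$.*

*Proof.* By Lemma 4.3(a), an unfaithful gap lies between a crowded member and the next member. This proves the first claim.

If a member is neither crowded nor largest in its family, the next member of $E_l$ is at a distance in $[\alpha_l,\delta_l]$. Some gap between them then has length in $[\delta_{l+1}/n^3,\delta_l]$. At most half of the members are largest in their families, so Lemma 4.1 gives $|E_l|\le2(u+\nu N)$. ∎

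We sort the families of levels $0$ and $D$ by mergesort.

At a short level, radix sort each family by the fractional part of $\varphi_l(s)$, computed to precision $n^{-10}$ from the fractional parts of its two items. (Here and below, one radix sort handles all families together.) Since $\alpha_l\ge\delta_l/n^8$, the uncrowded members are ordered correctly, and Lemma 2.1(a) finishes the sort. The total time is $O(N+Du\log n)=O(N)$.

In the rest of this section, $l$ ranges over the long levels with $1\le l<D$.

### 6.2 Stable Tuples and Owners

For $\tau\in A^t$, let $\Sigma\tau$ be the total value of its entries. Let $m(\tau,r)$ count the tuples $\tau'\in A^t$ with $|\Sigma\tau'-\Sigma\tau|\le r$. Call $\tau$ *stable* at level $l$ if

$$m(\tau,n^2\delta_l)<2\,m(\tau,\alpha_l/10).$$

Let $\eta_l(t)$ be the fraction of $t$-tuples that are unstable at level $l$.

**Lemma 6.3.** *(a) If $\tau,\tau'\in A^t$ are stable at level $l$ and $|\Sigma\tau-\Sigma\tau'|\le n^2\delta_l/2$, then $|\Sigma\tau-\Sigma\tau'|\le\alpha_l/5$.*

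*(b) For every $t$, we have $\sum_l\eta_l(t)\le5t\log(2n)$.*

*Proof.* If (a) fails, the two neighborhoods of radius $\alpha_l/10$ are disjoint, and both lie inside each neighborhood of radius $n^2\delta_l$. Stability then says that each of the two contains more tuples than the other, which is impossible.

For (b), the count $m(\tau,r)$ is nondecreasing in $r$ and lies between $1$ and $(2n)^t$. It at least doubles across $[\alpha_l/10,n^2\delta_l]$ whenever $\tau$ is unstable at level $l$. These intervals are disjoint for levels that are congruent modulo $5$. ∎

Let $L=\lceil\log^2n\rceil$. An item is an *owner* at level $l$ if it occurs in at least $n/L$ members of $E_l$. The set $O_l$ of owners satisfies

$$|O_l|\le2L|E_l|/n. \tag{3}$$

A member $s$ of $E_l$ is *owned* if one of its items is an owner. In that case we fix one such item and call it the owner of $s$.

**Lemma 6.4.** *Over all levels $l$, the families with at least two unowned members contain $O(N/\log n)$ unowned members.*

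*Proof.* Fix $l$. In each family, pair up the members that are unowned and uncrowded, leaving at most one unpaired. Let $V$ be the set of paired sums. Level $l$ contributes $O(|V|+u)$ to the count.

An *occurrence* in $\tau\in A^L$ is a pair of positions $(i,j)$ with $\tau_i\in X$, $\tau_j\in Y$, and $\tau_i+\tau_j\in V$. Let $c$ be the number of occurrences in a uniform tuple. By Lemma 6.2,

$$\mathbb E[c]=L(L-1)|V|/(4N)\le1.$$

Each item lies in fewer than $n/L$ sums of $V$. Thus, given an occurrence, the expected number of other occurrences sharing a position with it is at most $1$. Occurrences at disjoint positions are independent. Hence $\mathbb E[c^2]\le2\mathbb E[c]+\mathbb E[c]^2\le3\mathbb E[c]$.

Replacing the sum at an occurrence by its partner is an involution on tuples with a marked occurrence. It changes $\Sigma\tau$ by an amount between $\alpha_l$ and $\delta_l$. By Lemma 6.3(a), one of the two tuples is unstable. So at least half of all occurrences lie in unstable tuples, and the Cauchy–Schwarz inequality gives

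$$(\mathbb E[c]/2)^2\le\eta_l(L)\,\mathbb E[c^2]\le3\eta_l(L)\,\mathbb E[c].$$

Therefore $|V|=O(N\eta_l(L)/L^2)$. By Lemma 6.3(b), the sum over $l$ is $O(N\log n/L)$. ∎

Mergesort thus orders the unowned members of all families in $O(N)$ time. It remains to sort the owned members, after which one merge per family finishes the job.

### 6.3 Ranking the Owners

A *ranking* is a total order on $O_l$. Two owned members $s<s'$ of a family *conflict* if the owner of $s$ does not strictly precede the owner of $s'$.

We weight conflicts as follows. Let $s_1<s_2<\cdots$ be the owned members of a family. Starting at $s_i$, choose $r$ uniformly from $\{0,\dots,\lceil\log N\rceil\}$, and then an offset uniformly from $\{\pm1,\dots,\pm2^r\}$. The *weight* of the pair $\{s_i,s_j\}$ is the probability that the offset is $j-i$. This is symmetric in $i$ and $j$, and the total weight at each member is at most $1$. The *cost* of a ranking is the total weight of the conflicting pairs.

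**Lemma 6.5.** *If the conflicts in a family have total weight $c$, they can all be removed by deleting $O(c\log n)$ members.*

*Proof.* Suppose $s_i$ and $s_j$ conflict, with $i<j$. Every member between them conflicts with at least one of the two. So one of the two conflicts with at least $(j-i)/2$ members within $j-i$ positions of it. Taking $r=\lceil\log(j-i)\rceil$ shows that these conflicts have weight $\Omega(1/\log n)$. Delete every member whose conflicts weigh this much. ∎

**Lemma 6.6.** *There are rankings of the sets $O_l$ whose costs $c_l^*$ satisfy $\sum_lc_l^*=O(N/\log^6n)$.*

*Proof.* Fix $l$ with $O_l\ne\emptyset$. In this proof, items in arithmetic expressions stand for their values. We construct a random function $f:O_l\to\mathbb R$ and rank the owners by $f$.

Let $o$ be uniform in $O_l$, let $a_1,a_2,\dots$ be uniform in $A$, and let $\theta$ have density proportional to $\exp(-|\theta|/(n\delta_l))$, all independently. Put

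$$z_t=o+a_1+\dots+a_t+\theta.$$

Let $\pi_t(z)$ be the distribution of $o$ given $z_t=z$. Moving $z$ by at most $\delta_l$ changes each likelihood by a factor of at most $e^{1/n}$. It therefore changes $\pi_t(z)$ by $O(1/n)$ in total variation distance, which we denote by $d_{\rm TV}$.

Since $z_{t+1}=z_t+a_{t+1}$, the conditional entropies of $o$ satisfy

$$H(o\mid z_{t+1})-H(o\mid z_t)=\mathbb E\,\mathrm{KL}\bigl(\pi_t(z_t)\,\|\,\pi_{t+1}(z_{t+1})\bigr).$$

These nonnegative increments add up to at most $\log(2n)$. By Pinsker's inequality, some $t=t_l\le\lceil\log^{17}n\rceil$ satisfies

$$\mathbb E\,d_{\rm TV}\bigl(\pi_t(z_t),\pi_{t+1}(z_t+a_{t+1})\bigr)=O(\log^{-8}n). \tag{4}$$

Now draw one uniform $\tau\in A^t$ and one $\theta$, and put $z(o)=o+\Sigma\tau+\theta$ for every $o\in O_l$. For each $o$, draw $\hat o$ from $\pi_t(z(o))$ by correlated sampling [KT02]. This couples finitely many distributions so that any two of the draws differ with probability at most twice the total variation distance. Next draw $\tau_o$ from the distribution of $(a_1,\dots,a_t)$ given that the owner is $\hat o$ and $z_t=z(o)$. Define

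$$f(o)=z(o)-\hat o-\Sigma\tau_o.$$

We have resampled from the posterior distribution. Thus, for uniform $o$, the triple $(\hat o,\tau_o,f(o))$ has the same distribution as $(o,\tau,\theta)$.

For $o\in O_l$ and $a\in A$, define

$$\begin{aligned}\varepsilon(o,a)={}&2\,\mathbb E\,d_{\rm TV}\bigl(\pi_t(z(o)),\pi_{t+1}(z(o)+a)\bigr)\\&+\Pr[(\tau_o,a)\text{ is unstable}]+\Pr[|f(o)|>n^{3/2}\delta_l].\end{aligned}$$

By (4) and the preceding observation, the average of $\varepsilon$ over $O_l\times A$ is $O(\log^{-8}n)+\eta_l(t+1)$.

Consider uncrowded members $o+a$ and $o'+a'$ of one family, with owners $o$ and $o'$. Their difference $\gamma=o+a-o'-a'$ satisfies $\alpha_l\le|\gamma|\le\delta_l$. The numbers $z(o)+a$ and $z(o')+a'$ also differ by $\gamma$. By the triangle inequality for $d_{\rm TV}$, the following all hold except with probability $\varepsilon(o,a)+\varepsilon(o',a')+O(1/n)$:

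- $\hat o=\hat o'$;
- the tuples $(\tau_o,a)$ and $(\tau_{o'},a')$ are stable;
- $|f(o)|$ and $|f(o')|$ are at most $n^{3/2}\delta_l$.

In that case

$$(\Sigma\tau_o+a)-(\Sigma\tau_{o'}+a')=\gamma-\bigl(f(o)-f(o')\bigr).$$

The right side has absolute value at most $n^2\delta_l/2$, and hence at most $\alpha_l/5$ by Lemma 6.3(a). So $f(o)-f(o')$ is nonzero and has the sign of $\gamma$, and the two members do not conflict.

Each member carries weight at most $1$, and different members give different pairs $(o,a)$. By (3), the expected cost of the ranking is

$$O\Bigl(u+L|E_l|\bigl(\log^{-8}n+\eta_l(t_l+1)\bigr)\Bigr).$$

Some ranking attains this bound. Finally, $\sum_l|E_l|\le2N$, each $|E_l|$ is $O(N/\log^{50}n)$, and summing Lemma 6.3(b) over $t$ gives $\sum_l\eta_l(t_l+1)=O(\log^{35}n)$. The lemma follows. ∎

### 6.4 Learning the Rankings

An order on the vertices of a directed graph *violates* an arc if its tail does not strictly precede its head.

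**Lemma 6.7.** *Suppose a directed multigraph has at most $m\le n^2$ vertices and at most $m$ arcs, and some order violates $r$ arcs. In $O(m^2)$ time we can find an order that violates $O(r\log^4n+m/\log^2n)$ arcs.*

*Proof.* Let $\lambda=\lceil\log^4n\rceil$. While there is a cycle of length at most $2\lambda$, delete its arcs. Every order violates an arc of each cycle, so at most $2\lambda r$ arcs are deleted. This takes $O(m)$ breadth-first searches.

If arcs remain, choose a vertex. Its out-ball and in-ball of radius $\lambda$ share no other vertex, so one of them spans at most half of the arcs. Assume it is the out-ball; the other case is symmetric. Let $a_i$ be one plus the number of arcs spanned by the out-ball of radius $i$. Since $a_\lambda\le m+1$, some $i<\lambda$ has $a_{i+1}\le(1+O(\log^{-3}n))a_i$. Place this ball after all other vertices, and order both parts recursively.

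The split violates only the arcs leaving the ball, of which there are at most $a_{i+1}-a_i$. This number is zero if $a_i=1$. Otherwise charge $O(\log^{-3}n)$ to each arc inside the ball. An arc is charged only when its subproblem halves, so it is charged $O(\log n)$ times. There are fewer than $m$ splits, each taking $O(m)$ time. ∎

First, use mergesort on the owned members of any level-$l$ family that has more than $2|O_l|$ of them. Members without conflicts have distinct owners, so removing the conflicts from such a family requires deleting at least half of its owned members. By Lemmas 6.5 and 6.6, these families have $O(N/\log^5n)$ owned members in total. From now on, costs refer only to the other families.

Let $e_l$ be the number of owned members remaining at level $l$, and suppose $e_l>0$. Perform $m_l=|O_l|\lceil\log^6n\rceil$ independent trials. In a trial, choose one of these members uniformly, sort the owned members of its family, and choose an offset as in Section 6.3. If the offset leads to another member, add an arc from the owner of the smaller of the two to the owner of the larger. Apply Lemma 6.7 to the resulting graph to obtain a ranking.

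A trial takes $O(|O_l|\log n)$ time, so the time at level $l$ is $O(m_l^2)$. By (3) and Lemma 6.2,

$$\sum_lm_l^2=O\Bigl(\log^{12}n\cdot\max_l|O_l|\cdot\sum_l|O_l|\Bigr)=O(\nu L^2N\log^{12}n)=o(N).$$

For a ranking of cost $c$, a trial produces a violated arc with probability $2c/e_l$. Hence the ranking of Lemma 6.6 violates at most $2m_lc_l^*/e_l$ arcs in expectation. By Hoeffding's inequality, it is likely that for every $l$ and all $|O_l|!$ rankings, the observed fraction of violations is within $\log^{-2}n$ of its expectation. The computed rankings therefore have expected total cost

$$O\Bigl(\sum_l\bigl(c_l^*\log^4n+e_l/\log^2n\bigr)\Bigr)=O(N/\log^2n).$$

Radix sort the owned members of each family by the rank of their owners. By Lemma 6.5, deleting an expected $O(N/\log n)$ members in total leaves all these lists sorted. Lemma 2.1(a) then sorts them in $O(N)$ expected time. This proves Theorem 6.1.

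## A Rounding without a Floor Function

This appendix proves Lemma 4.2. Almost all gaps can be expressed using a forest and $O(n^{0.7})$ further vectors, and linear algebra in this dimension takes subquadratic time.

### A.1 Construction of the Subspaces

*Pin* each item independently with probability $\rho=n^{-0.31}$. It is likely that $O(n^{0.69})$ items are pinned. Sort the $O(n^{1.69})$ sums that contain a pinned item.

Form a graph whose vertices are the unpinned items and one vertex $\bot$ standing for all pinned items. Map each listed sum to its unpinned item, or to $\bot$ if it has none. For consecutive listed sums $s<s'$, join their images by an edge with vector $s'-s$ and length $\operatorname{val}(s'-s)$.

Compute a minimum spanning forest, and let $F_l$ consist of its edges of length at most $\delta_l$. The ends of every graph edge of length at most $\delta_l$ are connected in $F_l$.

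Independently, sample $m=\lceil n^{0.7}\rceil$ uniform gaps. Let $\Lambda_l$ be spanned by the vectors of $F_l$ and of the sampled gaps of length at most $\delta_l$. These subspaces are nested.

**Lemma A.1.** *For each $l$, the expected number of gaps that have length at most $\delta_l$ and lie outside $\Lambda_l$ is $O(n^{1.99})$.*

*Proof.* Call a gap *small* if its length is at most $\delta_l$. Components are those of $F_l$. If both sums of a small gap are listed, their images lie in one component.

An item $a$ is *matched* in a small gap containing it if its component contains $\bot$ or an item of the opposite sum. This is automatic if $a$ occurs in both sums. Fix $a$, and write each other small gap containing it as a pair $a+b$, $a'+b'$. There are at most $2n$ of them. Call an item a *frequent partner* of $a$ if it occurs in the opposite sum in at least $n^{0.65}$ of these gaps.

Let $a'$ be a frequent partner. Each sum lies in at most two gaps, so the gaps with partner $a'$ provide $\Omega(n^{0.65})$ disjoint sets $\{b,b'\}$. Except with probability $\exp(-\Omega(n^{0.03}))$, one of these sets is entirely pinned. Then $a$ and $a'$ lie in one component.

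Now consider the gaps containing no frequent partner in the opposite sum, and suppose there are at least $n^{0.99}$ of them. If any of their sets $\{b,a',b'\}$ is entirely pinned, then $a$ is in the component of $\bot$. Pad any set of size two with a private dummy item, pinned with probability $\rho$. Each item lies in $O(n^{0.65})$ of the sets, and each pair of items lies in $O(1)$. The number of entirely pinned sets has mean $\mu\ge n^{0.06}$ and variance $O(\mu+\mu n^{0.65}\rho^2)=O(\mu n^{0.03})$. By Chebyshev's inequality, it is zero with probability $O(n^{-0.03})$.

Thus $a$ is unmatched in $O(n^{0.99})$ gaps in expectation. Summing over $a$, an expected $O(n^{1.99})$ small gaps contain an unmatched item.

Call a component *minor* if it has at most $n^{0.31}$ vertices and avoids $\bot$. Let $V$ be spanned by $F_l$, the pinned items, and all items outside minor components. Modulo $F_l$ and the pinned items, the items of a component are equal, and those in the component of $\bot$ are zero. Hence $V/\operatorname{span}F_l$ has dimension $O(n^{0.69})$.

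Only $O(n^{1.31})$ sums have both items in one minor component. If a small gap contains no such sum and all its items are matched, then its items in minor components cancel in pairs. Its vector therefore lies in $V$.

Finally, fix the pinned items, and call a gap *eligible* if it is small and lies in $V$. Let $r_i$ be the probability that a fresh random gap is eligible but is not spanned by $F_l$ and the eligible gaps among the first $i$ samples. The sequence $r_i$ is nonincreasing. The sum $r_0+\dots+r_{m-1}$ is an expected increase in dimension, so it is $O(n^{0.69})$. Thus $r_m=O(n^{-0.01})$, which proves the lemma. ∎

Summing over $l$ and applying Markov's inequality gives Lemma 4.2(a).

### A.2 Construction of the Maps

We use two known results, both with Strassen's matrix multiplication.

- A largest nonsingular submatrix of an $O(m)\times O(m)$ matrix over a field can be found with $O(m^{2.81})$ field operations [IMH82].
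- A nonsingular integer system of order at most $m$, with matrix entries of $O(\log m)$ bits and right-hand entries of $O(m\log m)$ bits, can be solved exactly with $m^{2.81}\log^{O(1)}m$ bit operations [BLS19].

Fix $l$. Root each tree of $F_l$, using $\bot$ as the root of its own tree. The *core* items are the pinned items and the roots other than $\bot$. Up to sign and $O(1)$ pinned items, the vector of an edge is its child minus its parent, where $\bot$ counts as zero. So the edges and the core items form a basis of $\mathbb Z^A$.

In this basis, a difference of two sums has coordinates of magnitude $O(n)$, and it involves at most four roots. We can compute its coordinates in $O(n)$ time by following four paths.

The core coordinates of the sampled gaps of length at most $\delta_l$ form a matrix with at most $m$ rows and $O(m)$ nonzero columns. Find a largest nonsingular submatrix $H$, working modulo a random prime in $[n^8,2n^8]$. A nonzero minor has $O(m\log n)$ prime factors, so it is likely that this preserves the rank at every level.

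We obtain a second basis of $\mathbb Q^A$, consisting of

1. the edges of $F_l$,
2. the gaps indexing the rows of $H$, and
3. the *free* items, namely the core items that do not index columns of $H$.

The first two groups span $\Lambda_l$. By Cramer's rule and Hadamard's inequality, there is an integer $P=\Theta(m\log n)$ such that every difference of two sums has, in this basis, coordinates with numerators and denominators at most $2^P$ in absolute value.

Define a linear map $\psi$ on the second basis. For a vector $v$ in the first two groups, let $\psi(v)$ be $\operatorname{val}(v)/\delta_l$ rounded to $2P$ fractional bits. This ratio lies in $[0,1]$, so long division computes it with $O(P)$ doublings, subtractions, and comparisons. The remainder never exceeds twice the divisor. For a free item $a$, let $\psi(a)$ be an independent uniform integer in $[0,2^{2P})$.

Let $v$ be a difference of two sums. If $v\in\Lambda_l$, then

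$$|\psi(v)-\operatorname{val}(v)/\delta_l|\le2n\cdot2^{-P}.$$

Otherwise some free coordinate of $v$ has absolute value at least $2^{-P}$, so $|\psi(v)|<3$ with probability $O(2^{-P})$. It is likely that this happens for no $v$ and no $l$.

It remains to evaluate the map on items. Given values on the edges and the core items, one pass down the forest gives all item values with $O(n)$ additions of $O(P)$-bit numbers. The only unknown core values are those of the items indexing the columns of $H$. Make one pass with these unknowns set to zero. The resulting discrepancies on the gaps indexing the rows of $H$ form the right-hand side of a system with matrix $H$. Solve it, round the solution to binary fractions with error at most $n^{-30}$, and make a second pass.

Let $\varphi_l$ be the resulting linear map. On a difference of two sums it differs from $\psi$ by $O(n^{-28})$, so Lemma 4.2(b) holds. Its values have $O(P)=O(n^{0.71})$ bits. The total time over all levels is

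$$(nm+m^{2.81})\log^{O(1)}n=O(n^{1.98}).$$

This bound also covers extracting the residues $I_l(a)$, the tags, and the fractional bits used in Sections 4–6. The proof of Lemma 4.2 is complete. ∎
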